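\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{propose}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{{\sf EHM}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\mvol}{{\rm vol}^{\rm mot}}
\newcommand{\per}{{\rm per}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Nori motives and changes of variables]{Nori $n$-motives and algebraic changes of variables}
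\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be positive analytic algebraic functions on $[0,1]^n$. We prove that their integrals agree as formal periods of Nori motives of degree at most $n$ if and only if a single analytic algebraic diffeomorphism of $[0,1]^{n+1}$ carries one density to the other. This is an algebraic form of Moser's theorem on volume forms, and it has three consequences. For $n=1$ and algebraic coefficients, the equality $\int f=\int g$ is enough; likewise, smooth algebraic ovals of equal area are related by an area-preserving algebraic diffeomorphism. For arbitrary $n$, the effective period conjecture is equivalent to the assertion that every identity between periods is one change of variables. Finally, the conjecture of Ayoub and Barbieri-Viale on $n$-motives, extensions aside, says exactly that one auxiliary variable always suffices.
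\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Nori's category $\M$ of effective homological motives is the universal abelian category attached to the homology of pairs of varieties (see \cite{HMS}). Ayoub and Barbieri-Viale \cite{ABV} consider the category $\M'_n$ obtained from homology in degrees at most $n$. They conjecture that it is a thick subcategory of $\M$, and they identify the motives coming from curves with Deligne's $1$-motives. Attached to $\M'_n$ is a space $P_n$ of formal periods. For $n=1$ and over $\Qbar$, Huber and W\"ustholz \cite{HW} combined \cite{ABV} with transcendence theory to show that a formal period is determined by its value.

By definition, two integrals have the same formal period when some chain of relations among auxiliary varieties joins them. We give this condition a direct geometric meaning, for every $n$. Recall that a function is \emph{Nash} if it is real analytic and algebraic. A Nash function $f$ on $[0,1]^n$ has a formal integral $[f]\in P_n$, and these integrals span $P_n$. For positive $f$ and $g$, we prove that $[f]=[g]$ if and only if
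\begin{equation}\label{eq:intro}
\varphi^*\bigl(g(x)\,dx\wedge dt\bigr)=f(x)\,dx\wedge dt
\end{equation}
for some Nash diffeomorphism $\varphi$ of the closed cube $[0,1]^{n+1}$. More generally, Nash images of the cube in $\R^{n+1}$ are classified, up to volume-preserving Nash diffeomorphism, by a motivic volume in $P_n$ (see Theorem \ref{main}, the main result). In the smooth category the ordinary volume is the only invariant, by Moser's theorem \cite{Mo}.

The proof has a motivic half and a geometric half. The first (see Theorem \ref{present}) presents $P_n$ by Nash forms in $n$ variables, with relations given by closed forms in $n+1$ variables. It refines Ayoub's presentation of formal periods by algebraic functions on polydiscs of unbounded dimension \cite{Ay1,Ay2}, and the use of \'etale neighbourhoods is his idea. The second (see Theorem \ref{moser}) replaces Moser's flow, which is transcendental, by two algebraic substitutions. These move along two vector fields whose brackets span the tangent space, so that the Jacobian equation becomes linear and is solved by differentiation alone. The principle of solving underdetermined linear equations in this way is taken from Gromov \cite[\S2.3.8]{Gr}; compare also \cite{Ru}.

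Kontsevich and Zagier \cite{KZ} conjecture that identities between periods follow from additivity, changes of variables and Stokes' formula. One of their examples is Calabi's evaluation of $\zeta(2)$ by an ingenious substitution. Our theorem says that every identity between effective formal periods is given by a substitution (see Theorem \ref{KZ}). The closest earlier question that we know is that of Cresson and Viu-Sos \cite{CV}, who ask whether semialgebraic sets of equal volume are related by volume-preserving algebraic maps after cutting and stabilization. For Nash images of the square and for ovals, we answer it unconditionally, with neither cutting nor stabilization (see Theorem \ref{plane}). The transcendence input there is due to W\"ustholz and to Huber--W\"ustholz.

We do not prove the period conjecture or the conjecture of \cite{ABV} for $n\geq 2$; what we obtain are equivalent geometric statements (see Section \ref{sect-conj}). Deligne's conjecture on non-effective extensions of $1$-motives, left open in \cite{ABV}, is not addressed.

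\subsection*{\it Notation and Conventions}
We fix a real closed field $k\subset\R$, such as $\R$ or $\Qbar\cap\R$, and put $K=k(\sqrt{-1})\subset\C$. A variety is a reduced separated $K$-scheme of finite type. Homology and motives have rational coefficients.

A Nash function on a compact semialgebraic set is the germ along that set of a real analytic function whose graph is semialgebraic and \emph{defined over $k$}; see \cite{BCR}. Nash maps, forms and vector fields are defined accordingly. In Sections \ref{sect-per} and \ref{sect-pres}, Nash forms may have complex values. A map to $X(\C)$ is Nash if it is so in affine charts. A \emph{Nash embedding} of a domain of $\R^m$ in $\R^m$ is an injective Nash map with positive Jacobian. We often use that a Nash submanifold of $\R^q$ is a Nash retract of a neighbourhood \cite[\S8.9]{BCR}, and that $X(\C)$ is such a submanifold when $X$ is smooth and quasi-projective.

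We write $I=[0,1]$. On $\R^m$ we put $\vol=dx_1\wedge\dots\wedge dx_m$ and $\lambda=(-1)^{m-1}x_m\,dx_1\wedge\dots\wedge dx_{m-1}$, so that $d\lambda=\vol$.

\section{Periods of Nori $n$-motives}\label{sect-per}

In this section we recall the spaces $P_n$ and define the motivic volume.

\subsection{Formal periods}\label{formal}
Consider the diagram of triples $(X,Y,i)$, where $X$ is a variety, $Y\subset X$ is closed and $i\leq n$. Its arrows are the morphisms of pairs and the boundary arrows $(X,Y,i)\to(Y,Z,i-1)$. The category $\M'_n$ is Nori's universal category for singular homology on this diagram \cite[\S3.5]{ABV}.

Let $P_n$ be the $K$-vector space generated by symbols $(X,Y,i,\omega,\gamma)$, with $i\leq n$, $\omega\in H^i_{\dR}(X,Y)$ and $\gamma\in H_i(X,Y)$. The symbols are $K$-linear in $\omega$ and $\Q$-linear in $\gamma$, and each arrow $a:p\to q$ imposes the relations
$$(p,a^*\omega,\gamma)=(q,\omega,a_*\gamma).$$
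The colimit $P_\infty$ of the $P_n$ is the algebra of effective formal periods \cite[\S13.1]{HMS}. Integration gives maps $\per:P_n\to\C$.

Here de Rham cohomology is the relative hypercohomology, for the $h$-topology, of the sheafification $\Omega_h^\bullet$ of the de Rham complex. We need two facts from \cite{HJ} and \cite[Chapter 3]{HMS}.
\begin{itemize}
\item[(a)] We have $\Omega^p_h(X)=0$ for $p>\dim X$. Hence, if $\dim Z\leq n$ and $\dim W<n$, an $n$-form on $Z$ defines a class in $H^n_{\dR}(Z,W)$.
\item[(b)] If $X$ is smooth affine of dimension $n$ and $D$ is a simple normal crossing divisor, then $\Omega^n(X)\to H^n_{\dR}(X,D)$ is onto.
\end{itemize}

\subsection{Models}
Let $\cN^p(I^n)$ be the space of complex Nash $p$-forms on $I^n$. A \emph{model} of $I^n$ is a connected affine variety $X$, \'etale over $\Aff^n$, with a Nash section $s:I^n\to X(\C)$. By the theorem of Artin and Mazur \cite[Theorem 8.4.4]{BCR}, any finitely many Nash functions come from regular functions on a model. Any two models are dominated by a third, and $s^*$ is injective on regular forms.

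Let $D$ be the Zariski closure of $s(\partial I^n)$. It is a union of connected components of the smooth divisors $x_i=0$ and $x_i=1$, so it has simple normal crossings. The formula
$$\alpha(s^*\omega)=(X,D,n,\omega,[s])\qquad(\omega\in\Omega^n(X))$$
is compatible with morphisms of models. It therefore defines a linear map $\alpha:\cN^n(I^n)\to P_n$. We write $[f]=\alpha(f\,\vol)$, so that $\per[f]=\int_{I^n}f$.

Let $Z$ be affine and let $c:I^n\to Z(\C)$ be a Nash map sending $\partial I^n$ into a closed subvariety $W$. Then $c=e\circ s$ for some model and some morphism $e:(X,D)\to(Z,W)$. Hence
\begin{equation}\label{eq:cube}
(Z,W,n,\omega,[c])=(X,D,n,e^*\omega,[s]).
\end{equation}
By \ref{formal}(b), this lies in the image of $\alpha$. It equals $\alpha(c^*\omega)$ when $\omega$ is given by an $n$-form as in \ref{formal}(a).

\subsection{\/}
Let $\delta_{i,\epsilon}:I^n\to I^{n+1}$ be the inclusion of the facet $x_i=\epsilon$. For $\theta\in\cN^n(I^{n+1})$ we put
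$$\partial\theta=\sum_{i,\epsilon}(-1)^{i+\epsilon}\,\delta_{i,\epsilon}^*\theta\in\cN^n(I^n).$$

\begin{lemma}\label{boundary}
Let $\omega$ be an $n$-form on a smooth affine variety $U$, let $c:I^{n+1}\to U(\C)$ be Nash, and let $Z$ be the Zariski closure of $c(\partial I^{n+1})$. Then
$$\alpha(\partial c^*\omega)=(Z,\emptyset,n,\omega|_Z,c_*[\partial I^{n+1}]).$$
In particular, $\alpha(\partial\eta)=0$ for every closed $\eta\in\cN^n(I^{n+1})$.
\end{lemma}

\begin{proof}
Let $W$ be the Zariski closure of the images of the faces of codimension two. By \ref{formal}(a), $\omega$ defines a class in $H^n_{\dR}(Z,W)$. In $H_n(Z,W)$, the class $c_*[\partial I^{n+1}]$ becomes $\sum(-1)^{i+\epsilon}[c\circ\delta_{i,\epsilon}]$. The formula now follows from \eqref{eq:cube}.

For the last assertion, write $\eta=s^*\omega$ on a model $U$ of $I^{n+1}$. As $\omega$ is closed, the class of $\omega|_Z$ comes from $H^n_{\dR}(U)$. On the other hand, $s_*[\partial I^{n+1}]$ vanishes in $H_n(U)$.
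\end{proof}

\begin{defn}
A \emph{Nash box} is the image $A$ of a Nash embedding $u:I^{n+1}\to\R^{n+1}$. Its \emph{motivic volume} is
$$\mvol(A)=(Z,\emptyset,n,\lambda|_Z,[\partial A])\in P_n,$$
where $Z\subset\Aff^{n+1}$ is the Zariski closure of $\partial A$.
\end{defn}

By Stokes' formula, $\per(\mvol(A))$ is the volume of $A$. By Lemma \ref{boundary}, for \emph{every} parametrization $u$ of $A$ we have
\begin{equation}\label{eq:mvol}
\mvol(A)=\alpha(\partial u^*\lambda).
\end{equation}

\section{Formal periods as Nash forms}\label{sect-pres}

We set
$$Q_n=\cN^n(I^n)\big/\{\partial\eta\ :\ \eta\in\cN^n(I^{n+1}),\ d\eta=0\}.$$
By Lemma \ref{boundary}, $\alpha$ factors through $Q_n$. This section is devoted to the following result.

\begin{thm}\label{present}
The map $\alpha:Q_n\to P_n$ is an isomorphism. It identifies $P_n\to P_{n+1}$ with the map $\omega\mapsto\omega\wedge dx_{n+1}$.
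\end{thm}

To invert $\alpha$, we develop a theory of integration with values in $Q_n$. We begin with its Stokes formula.

\begin{lemma}\label{stokes}
The map $\omega\mapsto\omega\wedge dx_{p+1}$ induces a map $Q_p\to Q_{p+1}$. For $\theta\in\cN^{p-1}(I^p)$, we have $d\theta=\partial\theta\wedge dx_p$ in $Q_p$.
\end{lemma}

\begin{proof}
If $\eta\in\cN^p(I^{p+1})$ is closed, then $\eta\wedge dx_{p+2}$ is closed on $I^{p+2}$, and $\partial(\eta\wedge dx_{p+2})=\partial\eta\wedge dx_{p+1}$. For the second assertion, the closed form $d(x_{p+1}\theta)$ on $I^{p+1}$ satisfies
$$\partial\, d(x_{p+1}\theta)=(-1)^{p}\,(d\theta-\partial\theta\wedge dx_p).\qedhere$$
\end{proof}

For a variety $X$, let $C_\bullet(X)$ be the complex of rational cubical chains of $X(\C)$, modulo degenerate cubes. Let $C^N_\bullet(X)$ be the subcomplex spanned by Nash cubes.

\begin{lemma}\label{chains}
Let $X$ be smooth and quasi-projective, and let $D\subset X$ be a simple normal crossing divisor. The inclusion $C^N_\bullet\subset C_\bullet$ is a quasi-isomorphism for $X$ and for $D$, hence also for the pair $(X,D)$.
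\end{lemma}

\begin{proof}
View $X(\C)$ as a Nash submanifold of $\R^q$. Let $c:I^p\to X(\C)$ be a continuous cube with Nash facets. Put
$$L_ic=(1-x_i)\,c|_{x_i=0}+x_i\,c|_{x_i=1},\qquad b=c-\textstyle\prod_i(1-L_i)c.$$
The map $b:I^p\to\R^q$ involves only the proper faces of $c$, so it is Nash. It agrees with $c$ on $\partial I^p$. Thus $c-b$ is a uniform limit of polynomial maps with rational coefficients that are divisible by $\prod_i x_i(1-x_i)$. Add such a map to $b$ and retract onto $X(\C)$. The result is a Nash cube homotopic to $c$ relative to $\partial I^p$.

By induction on $p$ and the homotopy extension property, we can now choose a homotopy from every cube to a Nash cube, compatibly with facets, and constant on Nash cubes. This proves the claim for $X$ before dividing by degenerate cubes. The quotient by degenerate cubes is a natural direct summand, so the claim follows.

A Nash cube in $D$ lies in one of the components $D_j$, by analyticity. Hence $C^N_\bullet(D)$ is resolved by the complexes $C^N_\bullet(D_{j_0}\cap\dots\cap D_{j_a})$. These intersections are smooth, and we conclude by Mayer--Vietoris.
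\end{proof}

\begin{propose}\label{beta}
There are linear maps $\beta:P_n\to Q_n$, compatible with the passage from $n$ to $n+1$, such that $\beta\circ\alpha={\rm id}$.
\end{propose}

\begin{proof}
Consider the complexes of presheaves $\cC=\Hom(C_\bullet,Q_n)$ and $\cC_N=\Hom(C^N_\bullet,Q_n)$. A $p$-form $\omega$ on $X$, with $p\leq n$, defines a Nash cochain: its value on a cube $c$ is the image of $c^*\omega$ under $Q_p\to Q_n$. This cochain vanishes on degenerate cubes. The construction commutes with differentials for $p<n$, by Lemma \ref{stokes}. It sends closed $n$-forms to cocycles, by the definition of $Q_n$. We obtain morphisms of complexes of presheaves
$$\tau_{\leq n}\Omega^\bullet\longrightarrow\cC_N\longleftarrow\cC.$$

Now sheafify for the $h$-topology. Every variety is $h$-locally smooth and affine, so the right arrow becomes a quasi-isomorphism by Lemma \ref{chains}. Open coverings and proper surjections are of universal cohomological descent \cite[5.3.5]{De}. Hence $\cC$ satisfies descent for $h$-hypercoverings, and the hypercohomology of its sheafification is singular cohomology. For $i\leq n$, we thus get $K$-linear maps
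$$H^i_{\dR}(X,Y)=H^i_h(X,Y;\tau_{\leq n}\Omega^\bullet_h)\longrightarrow\Hom(H_i(X,Y),Q_n).$$
They come from a morphism in the derived category of $h$-sheaves. So they commute with morphisms of pairs and with boundary maps, just as the period isomorphism does. This defines $\beta$, and the compatibility in $n$ is clear.

Let $X$ be a model of $I^n$ and $\omega\in\Omega^n(X)$. The Nash cocycle $z$ attached to $\omega$ vanishes on $D$. By Lemma \ref{chains}, it is cohomologous, relative to $D$, to the restriction of a singular cocycle $z'$ of $(X,D)$. The class of $z'$ is then the image of the class of $\omega$. Therefore $\beta\alpha(s^*\omega)=z'(s)=z(s)=s^*\omega$.
\end{proof}

The next lemma serves to deal with varieties that are not quasi-projective.

\begin{lemma}\label{affine}
For every variety $X$ there is a morphism $X'\to X$, with $X'$ affine, which induces an isomorphism on homology after any base change.
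\end{lemma}

\begin{proof}
If $X$ is quasi-projective, use Jouanolou's affine bundle \cite{Jo}. In general, Chow's lemma gives a proper morphism $X_1\to X$, with $X_1$ quasi-projective, which is an isomorphism outside a nowhere dense closed subset $S$. Choose $X_1'\to X_1$ and, by induction on the dimension, $S'\to S$.

The variety $E'=(X_1'\times_XS')_{\rm red}$ is affine, and its map to $X_1\times_XS$ has the required property. For large $q$, its two projections lift to closed immersions into $X_1'\times\Aff^q$ and $S'\times\Aff^q$. Glue these two affine varieties along $E'$ to obtain $X'$. After any base change, the Mayer--Vietoris sequence of this closed covering maps to that of the modification $X_1\to X$. The five lemma concludes.
\end{proof}

\subsection{Proof of Theorem \ref{present}}
By Proposition \ref{beta}, it remains to show that every symbol $(X,Y,i,\omega,\gamma)$ lies in the image of $\alpha$. Put $Y_0=Y\times\Aff^1\cup X\times\{0\}$ and $Y_1=Y_0\cup X\times\{1\}$. The arrows
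$$(X\times\Aff^1,Y_1,i+1)\longrightarrow(Y_1,Y_0,i)\longleftarrow(X,Y,i)$$
induce isomorphisms, so we may assume that $i=n$. By Lemma \ref{affine}, we may assume that $X$ is affine.

Represent $\gamma$ by a semialgebraic chain defined over $k$. Embed $X(\C)$ in $(X\times\overline X)(\C)$ by $x\mapsto(x,\bar x)$, where $\overline X$ is the conjugate variety. Let $Z$ and $W$ be the Zariski closures of the supports of the chain and of its boundary. Then $\dim Z\leq n$ and $\dim W<n$, and $\gamma$ lifts along the projection $(Z,W)\to(X,Y)$. So we may replace $(X,Y)$ by $(Z,W)$.

We are free to enlarge $W$ to any $W'$ of dimension less than $n$. Indeed, $W'$ is affine, so $H^n_{\dR}(W',W)=0$ and $\omega$ lifts to $H^n_{\dR}(Z,W')$. Thus we may assume that $Z\smallsetminus W$ is smooth and that $W$ contains the components of $Z$ of dimension less than $n$. Take a projective resolution which is an isomorphism over $Z\smallsetminus W$ and turns $W$ into a simple normal crossing divisor. It does not change the relative homology. So Lemma \ref{chains} shows that $\gamma$ is a linear combination of Nash cubes. Enlarge $W$ once more so that it contains all their facets, and apply \eqref{eq:cube} to each cube. \hfill$\square$

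\smallskip

We will use the theorem in the following form.

\begin{cor}\label{extend}
Let $\theta$ be a real Nash $n$-form on $I^{n+1}$ with $\alpha(\partial\theta)=0$. There is a closed real Nash form having the same pullback as $\theta$ to every facet.
\end{cor}

\begin{proof}
By Theorem \ref{present}, we may subtract a closed form and assume that $\partial\theta=0$. Let $\pi_i:I^{n+1}\to I^n$ forget $x_i$, and let $\kappa_i:I^{n+1}\to I^n$ replace $(x_i,x_{i+1})$ by $x_ix_{i+1}$. For $\omega\in\cN^n(I^n)$, the forms $\pi_i^*\omega$ and $\kappa_i^*\omega$ are closed. The first pulls back to $\omega$ on the facets $x_i=0$ and $x_i=1$, and the second does so on the facets $x_i=1$ and $x_{i+1}=1$. All other pullbacks vanish, and both forms are killed by $\partial$.

These pairs connect all the facets. By subtracting such forms, we can therefore make $\theta$ vanish on every facet but one. It then vanishes on the last one, since $\partial\theta=0$. Finally, take real parts.
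\end{proof}

\section{Moser's theorem without a flow}

This section is independent of the previous two. All forms are real, and limits are taken in the $C^\infty$ topology.

\subsection{The setting}
Let $M\subset\R^m$, with $m\geq2$, be a product of $s$ closed unit balls. We will need the cube and the disc. Let $x^{(i)}$ be the variable in the $i$-th ball, and put
$$\rho_i=1-|x^{(i)}|^2,\qquad E_i=-\tfrac12\,x^{(i)}\cdot\partial/\partial x^{(i)}.$$
The $i$-th \emph{face} of $M$ is $\{\rho_i=0\}$. We have $E_i\rho_i=1-\rho_i$, and $E_i\rho_l=0$ for $l\neq i$.

A diffeomorphism of $M$ is \emph{admissible} if it preserves the orientation and each face. A form is \emph{relative} if its pullback to each face is zero. Smooth relative forms compute $H^*(M,\partial M;\R)$, which is $\R$ in degree $m$ and zero otherwise.

For any form $\theta$, we have $(E_i\rho_i)\,\theta=d\rho_i\wedge\iota_{E_i}\theta+\iota_{E_i}(d\rho_i\wedge\theta)$. So if $\theta$ pulls back to zero on the $i$-th face, then
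\begin{equation}\label{eq:normal}
\theta\equiv d\rho_i\wedge\iota_{E_i}\theta\pmod{\rho_i}.
\end{equation}
We also recall that a map $M\to\R^m$ which is $C^1$-close to an embedding is an embedding, and that two embeddings which agree on $\partial M$ have the same image.

\begin{thm}\label{moser}
Let $u,v:M\to\R^m$ be Nash embeddings, and put $\mu=u^*\vol$ and $\nu=v^*\vol$. Assume that, for every admissible Nash diffeomorphism $\psi$, the form $\psi^*\nu-\mu$ is the differential of a relative Nash form. Then $\varphi^*\nu=\mu$ for some admissible Nash diffeomorphism $\varphi$. Moreover, every smooth admissible solution of this equation is a limit of Nash solutions.
\end{thm}

The proof is given in \ref{proof-moser}, after three lemmas. We put $r=2m$.

\begin{lemma}\label{bracket}
Let $X$ be a nowhere vanishing smooth vector field near a compact set $A\subset\R^m$. There is a polynomial automorphism $T$ of $\R^m$, with rational coefficients and Jacobian $1$, such that for $Y=T^*\partial_1$ the fields
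$$X,\ \ad_XY,\ \dots,\ \ad_X^rY$$
span $\R^m$ at every point of $A$.
\end{lemma}

\begin{proof}
A \emph{shear} is a field $S(y)=\ell(y)^jw$, where $\ell$ is a linear form and $\ell(w)=0$. Its flow $y\mapsto y+aS(y)$ consists of polynomial automorphisms of Jacobian $1$. Shears with rational coefficients span the polynomial fields of divergence zero (see \cite{An}). Indeed, the homogeneous fields of divergence zero and given degree form an irreducible representation of ${\rm SL}_m$.

Choose rational shears $S_1,\dots,S_q$ spanning the fields of divergence zero and degree at most $r+1$. For $a\in\R^q$, let $T_a$ be the composite of their flows at times $a_1,\dots,a_q$, and put $Y_a=T_a^*\partial_1$.

The derivatives of $Y_a$ at $a=0$ are the fields $-\partial_1S_i$. They span all fields $W$ of divergence zero and degree at most $r$. In fact $W=\partial_1S$, where
$$S=\int_0^{x_1}W\,dx_1-\Bigl(\int_0^{x_2}W_1|_{x_1=0}\,dx_2\Bigr)\partial_2$$
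has divergence zero.

Now consider
$$F(x,a)=\bigl(\ad_X^jY_a(x)\bigr)_{1\leq j\leq r}\in\bigl(\R^m/\R X(x)\bigr)^r.$$
Fix $x$, and choose $\ell$ with $\ell(X(x))=1$. For $w\in\ker\ell$, the field $W(y)=\ell(y-x)^jw$ has divergence zero. It satisfies $\ad_X^iW(x)=0$ for $i<j$, and $\ad_X^jW(x)=j!\,w$. Hence $F(x,-)$ is a submersion at $a=0$. By compactness, this remains true for all $x$ near $A$ and all small $a$.

The $r$-tuples which do not span a space of dimension $m-1$ form a finite union of submanifolds of codimension at least $r-m+2>m$. Their inverse image under $F$ has dimension less than $q$, so its projection to $\R^q$ has measure zero. Thus the set of suitable $a$ is non-empty. It is open, so it contains a rational point.
\end{proof}

\begin{lemma}\label{approx}
Let $\varphi_0$ be a smooth admissible diffeomorphism with $\varphi_0^*\nu=\mu$, and let $e\geq0$. Then $\varphi_0$ is a limit of admissible Nash diffeomorphisms $\psi$ such that $\psi^*\nu-\mu$ is divisible by each $\rho_i^e$.
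\end{lemma}

\begin{proof}
We have $|\varphi_0^{(i)}|^2+\rho_ia_i=1$ with $a_i$ smooth and positive. Approximate $\varphi_0^{(i)}$ and $a_i$ by polynomials $F_i$ and $b_i$ with rational coefficients, and put
$$\psi^{(i)}=F_i\big/\sqrt{|F_i|^2+\rho_ib_i}.$$
Then $\psi$ is Nash and tends to $\varphi_0$, and $\rho_i\circ\psi$ is a positive multiple of $\rho_i$. Hence $\psi$ is eventually an admissible diffeomorphism. The function $J=\psi^*\nu/\mu$ tends to $1$.

We now correct $\psi$, one face and one order at a time. Suppose that $J-1$ is divisible by $\rho_l^e$ for $l<i$, and by $\rho_i^j$ for some $j\geq0$. Put
$$c=\frac{J^{-1}-1}{j+1},\qquad\sigma(x)=x+\rho_i\,c\,E_i(x).$$
The map $\sigma$ moves only $x^{(i)}$, fixes the $i$-th face, and tends to the identity. So it is eventually an admissible Nash diffeomorphism.

Modulo $\rho_i^{j+1}$, we have $\sigma\equiv{\rm id}$ and $\det d\sigma\equiv1+(j+1)c=J^{-1}$. Hence $(\psi\sigma)^*\nu\equiv\mu$ modulo $\rho_i^{j+1}$. The same holds modulo $\rho_l^e$ for $l<i$, because $\rho_l^e$ divides $c$, and $\det d\sigma$ involves only derivatives in $x^{(i)}$. Replace $\psi$ by $\psi\sigma$. After $se$ such steps we are done.
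\end{proof}

\begin{lemma}\label{primitive}
Let $e\geq 0$, and let $\delta$ run through a sequence of Nash $m$-forms tending to $0$. Assume that each $\delta$ is the differential of a relative Nash form and is divisible by every $\rho_i^{2^se}$. Then $\delta=d\theta$, where the forms $\theta$ are Nash, are divisible by every $\rho_i^e$, and tend to $0$.
\end{lemma}

\begin{proof}
\emph{Step 1: small primitives.} The map $d$, from smooth relative $(m-1)$-forms to $m$-forms of integral zero, is a continuous surjection of Fr\'echet spaces. By the open mapping theorem, $\delta=d\theta'$ with $\theta'$ smooth, relative and tending to $0$. Let $\theta$ be a relative Nash primitive of $\delta$. Since $H^{m-1}(M,\partial M)=0$, we have $\theta-\theta'=d\gamma$ with $\gamma$ smooth and relative.

By \eqref{eq:normal}, $\gamma=\rho_1\gamma'+d\rho_1\wedge\iota_{E_1}\gamma$. Both $\gamma'$ and $\iota_{E_1}\gamma$ pull back to zero on the other faces. Continuing, we write $\gamma$ as a sum of terms $\epsilon_1\wedge\dots\wedge\epsilon_s\wedge\gamma''$ with $\epsilon_i\in\{\rho_i,d\rho_i\}$. Hence $\gamma$ is a limit of relative polynomial forms $\widetilde\gamma$ with rational coefficients. Replacing $\theta$ by $\theta-d\widetilde\gamma$, we may assume that $\theta$ tends to $0$.

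\smallskip
\noindent\emph{Step 2: vanishing along the faces.} Suppose that $\theta$ is relative and that $\theta=\rho_i^j\theta_j$, with $0\leq j\leq2^se$. Then $\theta_j$ pulls back to zero on the $i$-th face. For $j=0$ this is the hypothesis. For $j>0$ it holds because $\rho_i^j$ divides
$$d\theta=j\rho_i^{j-1}d\rho_i\wedge\theta_j+\rho_i^j\,d\theta_j.$$
By \eqref{eq:normal} applied to $\theta_j$, the form
$$\theta-\frac1{j+1}\,d(\rho_i\,\iota_{E_i}\theta)$$
is divisible by $\rho_i^{j+1}$. It is again a relative Nash primitive of $\delta$ tending to $0$. Its order of vanishing along any other face has dropped by at most one.

For $i=1,\dots,s$ in turn, apply this operation with $j=0,\dots,2^{s-i}e-1$. The final order along the $i$-th face is at least $2^{s-i}e-\sum_{l>i}2^{s-l}e=e$.
\end{proof}

\subsection{Proof of Theorem \ref{moser}}\label{proof-moser}
We proceed in three steps.

\smallskip
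\noindent\emph{Step 1: two vector fields.} Write $\nu-\mu=d\theta_0$ with $\theta_0$ relative. The fields $\xi_t$ defined by $\iota_{\xi_t}(\mu+t\,d\theta_0)=-\theta_0$ are tangent to the faces. As in \cite{Mo}, their flow gives a smooth admissible $\varphi_0$ with $\varphi_0^*\nu=\mu$. We fix any such $\varphi_0$.

For an embedding $w=(w_1,\dots,w_m):M\to\R^m$, define the field $V_w$ by
$$\iota_{V_w}\mu=dw_2\wedge\dots\wedge dw_m.$$
It vanishes nowhere and has divergence zero with respect to $\mu$. For every function $h$, we have the exact formula
\begin{equation}\label{eq:linear}
(w_1+h,w_2,\dots,w_m)^*\vol=w^*\vol+V_w(h)\,\mu.
\end{equation}
Put $X_0=V_{v\varphi_0}$ and $Y=V_u=u^*\partial_1$. Apply Lemma \ref{bracket} to $u_*X_0$ on $u(M)$, and replace $u$ by $T\circ u$. This does not change $\mu$, and now $X_0,\ad_{X_0}Y,\dots,\ad_{X_0}^rY$ span every tangent space of $M$.

\smallskip
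\noindent\emph{Step 2: the linear equation.} We use Lemma \ref{approx}, the hypothesis and Lemma \ref{primitive}. They give a sequence of admissible Nash diffeomorphisms $\psi\to\varphi_0$ and Nash vector fields $\zeta\to0$, divisible by each $\rho_i^{r+1}$, such that
$$\psi^*\nu=\mu+d(\iota_\zeta\mu)=(1+\operatorname{div}\zeta)\,\mu.$$
The Nash fields $X=V_{v\psi}$ tend to $X_0$. So the fields $Z_0=X$ and $Z_j=\ad_X^jY$, for $1\leq j\leq r$, eventually span every tangent space. Let $Z$ be the matrix with columns $Z_j$, and put $(c_j)_j=Z^{t}(ZZ^{t})^{-1}\zeta$. Then $\zeta=\sum_jc_jZ_j$. The functions $c_j$ are Nash, are divisible by each $\rho_i^{r+1}$, and tend to $0$.

Each $Z_j$ has divergence zero, so $\operatorname{div}\zeta=\sum_jZ_j(c_j)$. As a differential operator, $Z_j$ is a homogeneous non-commutative polynomial of degree $j+1$ in $X$ and $Y$. Sort its monomials by their first letter. This gives $Z_j=Y\circ A_j-X\circ B_j$, with $A_j$ and $B_j$ homogeneous of degree $j$. With $h=\sum_jA_j(c_j)$ and $h'=\sum_jB_j(c_j)$, we obtain
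\begin{equation}\label{eq:solve}
\operatorname{div}\zeta=Y(h)-X(h').
\end{equation}
The functions $h$ and $h'$ are Nash and tend to $0$. They vanish on $\partial M$, since $A_j$ and $B_j$ have order at most $r$.

\smallskip
\noindent\emph{Step 3: two substitutions.} Consider the Nash maps
$$p=u+(h,0,\dots,0),\qquad q=v\psi+(h',0,\dots,0).$$
They tend to $u$ and $v\varphi_0$, so they are eventually embeddings. They agree with $u$ and $v\psi$ on $\partial M$, so their images are $u(M)$ and $v(M)$. By \eqref{eq:linear} and \eqref{eq:solve},
$$q^*\vol=(1+\operatorname{div}\zeta+X(h'))\,\mu=(1+Y(h))\,\mu=p^*\vol.$$
Hence $\varphi=v^{-1}\circ q\circ p^{-1}\circ u$ is a Nash diffeomorphism of $M$ with $\varphi^*\nu=\mu$. It agrees with $\psi$ on $\partial M$, so it is admissible, and it tends to $\varphi_0$. \hfill$\square$

\section{Motivic volume versus Nash equivalence}

We can now combine the two halves. Let $n\geq1$.

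\begin{thm}\label{main}
Let $A,B\subset\R^{n+1}$ be Nash boxes. There is a Nash diffeomorphism $A\to B$ of Jacobian $1$ if and only if $\mvol(A)=\mvol(B)$ in $P_n$.
\end{thm}

\begin{proof}
Let $u$ parametrize $A$. If $\Phi:A\to B$ has Jacobian $1$, then $v=\Phi\circ u$ parametrizes $B$, and $v^*\lambda-u^*\lambda$ is closed. The motivic volumes agree by \eqref{eq:mvol} and Lemma \ref{boundary}.

Conversely, assume that they agree, and let $v$ parametrize $B$. We regard $I^{n+1}$ as a product of balls of dimension one. Let $\psi$ be an admissible Nash diffeomorphism, and put $\theta=(v\psi)^*\lambda-u^*\lambda$. Since $v\psi$ also parametrizes $B$, formula \eqref{eq:mvol} gives $\alpha(\partial\theta)=0$. By Corollary \ref{extend}, there is a closed Nash form $\eta$ such that $\theta-\eta$ is relative. Its differential is $\psi^*v^*\vol-u^*\vol$. So Theorem \ref{moser} applies, and $v\circ\varphi\circ u^{-1}$ is the required map.
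\end{proof}

\subsection{\/}
Let $f$ and $g$ be positive Nash functions on $I^n$, and let $N>n$. We view them as functions on $I^N$ which depend only on the first $n$ variables. We write $f\sim_Ng$ if $\varphi^*(g\,\vol)=f\,\vol$ for some Nash diffeomorphism $\varphi$ of $I^N$. For $N=n+1$, this is \eqref{eq:intro}.

\begin{cor}\label{density}
We have $f\sim_Ng$ if and only if $[f]=[g]$ in $P_{N-1}$.
\end{cor}

\begin{proof}
By the second assertion of Theorem \ref{present}, we may assume that $N=n+1$. The embedding $u_f(x,t)=(x,tf(x))$ parametrizes the region under the graph of $f$. We have $u_f^*\vol=f\,dx\wedge dt$ and $\partial u_f^*\lambda=f\,dx$. By \eqref{eq:mvol}, this region has motivic volume $[f]$. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
The auxiliary variable cannot be omitted. Take $g=1$ and
$$f(x)=1+\frac1{1+x}-\frac1{2-x}.$$
The closed Nash form $\eta=d\log(2+tx(1-x))$ satisfies $\partial\eta=(g-f)\,dx$, so $f\sim_2g$. But a change of variables on $I$ would be a primitive of $f$, and these are transcendental.
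\end{remark}

\section{The case of $1$-motives}

In this section $k=\Qbar\cap\R$, and we show that in the plane the motivic volume can be replaced by the area. An \emph{oval} is a compact region of $\R^2$ bounded by a simple closed curve which is a Nash submanifold.

\begin{thm}\label{plane}
\emph{(a)} Two positive Nash functions on $I$ have the same integral if and only if $f\sim_2g$.

\emph{(b)} Two Nash boxes in $\R^2$, or two ovals, have the same area if and only if they are related by a Nash diffeomorphism of Jacobian $1$.
\end{thm}

\subsection{Transcendence}\label{transc}
We use the following two results.
\begin{itemize}
\item[(a)] All $\Qbar$-linear relations among the periods of pairs $(C,D)$, where $C$ is a smooth affine curve and $D$ is finite, follow from bilinearity and functoriality \cite[Theorem 13.3]{HW}.
\item[(b)] Let $G$ be a connected commutative algebraic group over $\Qbar$, and let $w\in\Lie G_{\C}$ have an algebraic exponential. There is a connected algebraic subgroup $H$ over $\Qbar$, with $w\in\Lie H_{\C}$, such that every invariant form over $\Qbar$ vanishing on $w$ comes from $G/H$. This is W\"ustholz's analytic subgroup theorem \cite[Theorem 6.2]{HW}.
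\end{itemize}
By Theorem \ref{present}, the pairs in (a) span $P_1$. Hence $\per:P_1\to\C$ is injective.

\begin{lemma}\label{disc}
Let $c$ be a continuous map from the closed unit disc $\Delta$ to a Nash submanifold of $\R^q$, and assume that $c$ is Nash on $\partial\Delta$. Then $c$ is a uniform limit of Nash maps with the same boundary values. If $c$ is smooth, the convergence may be taken to be $C^\infty$.
\end{lemma}

\begin{proof}
By Efroymson's extension theorem \cite[\S8.9]{BCR}, the boundary values extend to a Nash map $b:\Delta\to\R^q$. Approximate $c-b$ by $1-|x|^2$ times a polynomial map with rational coefficients. Add $b$, and retract onto the submanifold.
\end{proof}

\subsection{Proof of Theorem \ref{plane}}
Part (a) and the case of boxes follow from the injectivity of $\per$ on $P_1$, by Corollary \ref{density} and Theorem \ref{main}. It remains to treat two ovals of the same area.

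\smallskip
\noindent\emph{Step 1:} An oval $A$ is the image of a Nash embedding of $\Delta$. To see this, take an orientation-preserving smooth diffeomorphism $\Delta\to A$. Approximate its boundary values by a polynomial map followed by the retraction onto $\partial A$. Perturb the diffeomorphism so that it has these new boundary values, and apply Lemma \ref{disc} with target $\R^2$.

\smallskip
\noindent\emph{Step 2:} Let $u$ and $v$ parametrize the two ovals. For an admissible Nash $\psi$, the form $\theta=(v\psi)^*\lambda-u^*\lambda$ has integral zero on $\partial\Delta$. By Theorem \ref{moser}, it is enough to find a closed Nash form on $\Delta$ with the same pullback to $\partial\Delta$.

By the theorem of Artin and Mazur, $\theta|_{\partial\Delta}=c^*\omega$, where $\omega$ is a regular form on a connected smooth affine curve $C$ and $c:\partial\Delta\to C(\C)$ is Nash. There is a morphism from $C$ to a generalized Jacobian $G$ such that $\omega$ is the pullback of an invariant form $\omega_G$ \cite[Chapter V]{Se}. The loop $c$ defines an element $w$ of $\pi_1(G(\C))=\ker(\exp_G)$, and $\omega_G(w)=\int_{\partial\Delta}\theta=0$.

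Let $H$ be as in \ref{transc}(b). Then $\omega_G$ descends to an invariant, hence closed, form on $G/H$. The image of $w$ in $\Lie(G/H)_{\C}$ is zero, so the loop is contractible in $(G/H)(\C)$. By Lemma \ref{disc}, it extends to a Nash map $\Delta\to(G/H)(\C)$. Pull the invariant form back along this map and take its real part. \hfill$\square$

\section{On the period conjecture and the conjecture on $n$-motives}\label{sect-conj}

We end by translating these conjectures into statements about changes of variables.

\subsection{\/}
Let $k=\Qbar\cap\R$, and let $\varpi\in P_1$ be the formal period of $dz/z$ on the unit circle. The \emph{effective period conjecture} asserts that $\per$ is injective on $P_\infty$; it is the motivic form of the conjecture of \cite{KZ}. The \emph{period conjecture} asserts the same for $P_\infty[\varpi^{-1}]$; it is a strong form of Grothendieck's conjecture (see \cite{Ay2} and \cite[\S13.2]{HMS}).

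\begin{thm}\label{KZ}
Let $f$ and $g$ range over the pairs of positive Nash functions, on cubes of all dimensions, which have equal integrals.

\emph{(a)} The effective period conjecture holds if and only if, for each such pair, $f\sim_Ng$ for some $N$.

\emph{(b)} The period conjecture holds if and only if, for each such pair, there are $j$ and $N$ with
$$\frac{f(x)}{(1+z_1^2)\cdots(1+z_j^2)}\ \sim_N\ \frac{g(x)}{(1+z_1^2)\cdots(1+z_j^2)}.$$
\end{thm}

\begin{proof}
By Theorem \ref{present}, the kernel of $\per$ on $P_\infty$ is spanned by the classes $[h]$ of real Nash functions of integral zero. Adding a large integer to $h$, we see that it is spanned by the differences $[f]-[g]$. So (a) follows from Corollary \ref{density}.

The period conjecture says that every element of this kernel is killed by a power of $\varpi$. We have $\varpi=8\sqrt{-1}\,[1/(1+z^2)]$, because $\per$ is injective on $P_1$. A product of models is a model, so $[f]\cdot[f']=[f(x)f'(z)]$. Thus (b) also follows from Corollary \ref{density}.
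\end{proof}

Now let $k$ be arbitrary. With rational coefficients, the conjecture of \cite[\S3.5]{ABV} consists of condition (a) below, together with the stability of the image under extensions.

\begin{thm}\label{ABV}
For $n\geq1$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] the functor $\M'_n\to\M$ is fully faithful, and its essential image is stable under sub-quotients;
\item[(b)] for positive Nash functions $f$ and $g$ on $I^n$, the relation $f\sim_Ng$ for some $N$ implies $f\sim_{n+1}g$.
\end{itemize}
They hold for $n=1$.
\end{thm}

\begin{proof}
A diagram category is the category of finite-dimensional comodules over a coalgebra. The period isomorphism identifies the complexification of this coalgebra with that of the space of formal periods of the diagram \cite[Chapters 7 and 8]{HMS}. A morphism of coalgebras is injective if and only if the induced functor is fully faithful with essential image stable under sub-quotients (see the proof of \cite[Proposition 2.21]{DM}). So (a) means that $P_n\to P_\infty$ is injective.

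By Theorem \ref{present}, the kernel of this map, viewed in $Q_n$, is stable under complex conjugation. Hence it is spanned by the differences $[f]-[g]$ that it contains, with $f$ and $g$ positive. By Corollary \ref{density}, it vanishes if and only if (b) holds.

For $n=1$, consider the sub-diagram of smooth affine curves with finitely many marked points. Its category embeds fully faithfully in $\M$, with image stable under sub-quotients \cite[Theorem 5.6, Proposition 6.8 and Corollary 7.2]{ABV}. So its formal periods inject into $P_\infty$. They also surject onto $P_1$, by Theorem \ref{present}. Therefore $P_1\to P_\infty$ is injective.
\end{proof}

\end{document}
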